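\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Cat}{\operatorname{Cat}}
\newcommand{\eps}{\varepsilon}
\newcommand{\sd}{\mathbin{\triangle}}

\title{A Minkowski bound for hyperbolic sphere packings of every radius}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the optimal Bowen--Radin density of packings of hyperbolic $n$-space by balls of radius $r$ is at least $c\,n^{-3/2}2^{-n}$ for all $n\ge2$ and $r>0$, where $c>0$ is absolute. The best previous lower bound was $(2\cosh r)^{-(n-1)}$, up to a factor polynomial in $n$ and $r$. The improvement is exponential both in the dimension and in the radius. Any further exponential improvement in the dimension would give one for Euclidean space. We also show that the optimal density is bounded below independently of $r$ in every rank one symmetric space of noncompact type, and decays at most polynomially in higher rank. The main tool is a general theorem that produces invariant random independent sets from a non-invariant ordering of the vertices.
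\end{abstract}

\section{Introduction}

Let $S$ be a symmetric space of noncompact type, for example the hyperbolic space $\HH^n$ of curvature $-1$. Let $G$ be the identity component of its isometry group, $o$ a base point, and $B_r=B_r(o)$. A random $2r$-separated subset of $S$ with $G$-invariant law has an \emph{intensity} $\lambda$, the expected number of points per unit volume. The balls of radius $r$ about its points form a packing of \emph{density} $\lambda\vol(B_r)$. The \emph{optimal density} $\Delta_S(r)$ is the supremum of these densities. This notion is due to Bowen and Radin \cite{BR1,BR2}. See \cite{W1} for general $S$ and for the equivalent definition by individual packings. We write $\Delta_{\R^n}$ for the Euclidean optimal density.

\subsection*{Known results}

Cohn and Zhao \cite{CZ} proved that, uniformly in $r$,
\begin{equation}\label{eq:CZ}
\Delta_{\HH^n}(r)\le 2^{-(0.599+o(1))n}.
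\end{equation}
Wackenhuth \cite{W1,W2} proved the linear programming upper bound that they conjectured, and extended it to other symmetric spaces.

Lower bounds have been much weaker. In $\R^n$ a maximal packing has density at least $2^{-n}$, and this bound of Minkowski has only been improved by polynomial factors \cite{CJMS,Kl,GGS}. In $\HH^n$ the same argument gives only the \emph{covering bound}
\[
\frac{\vol(B_r)}{\vol(B_{2r})}\asymp(2\cosh r)^{-(n-1)}.
\]
The best general result we know of is due to Gil Fern\'andez, Kim, Liu and Pikhurko \cite{FKLP}: as $n\to\infty$, uniformly in $r$,
\begin{equation}\label{eq:FKLP}
\Delta_{\HH^n}(r)\ge(1-o(1))\,n\log(\sqrt n\cosh 2r)\,\frac{\vol(B_r)}{\vol(B_{2r})}.
\end{equation}
Thus the gap between the exponents in the upper and lower bounds is unbounded as $r$ grows. For $n=2$ the optimal density is known along a sequence of radii tending to infinity, and it tends to $3/\pi$ along that sequence; see \cite{BR1,BMP}. For general fixed $n$ we know of no previous lower bound that does not tend to zero exponentially in $r$.

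\subsection*{New results}

\begin{theorem}\label{thm:main}
For all $n\ge2$ and $r>0$,
\[
\Delta_{\HH^n}(r)\ \ge\ 10^{-5}\,2^{-n}\max\Big\{n^{-3/2},\ \frac1{\cosh r}\Big\}.
\]
\end{theorem}

This improves \eqref{eq:FKLP} by the factor $(\cosh r)^{n-1}$, up to a polynomial in $n$ and $r$. (For very small radii, of order at most $\sqrt{(\log n)/n}$, the bound \eqref{eq:FKLP} can be the better one.) Together with \eqref{eq:CZ} it shows that $\log\Delta_{\HH^n}(r)=-\Theta(n)$ uniformly in $r$. We do not prove that the base $2$ is optimal. However, the following elementary comparison shows that improving it, along any sequence of radii, would improve Minkowski's Euclidean bound exponentially.

\begin{proposition}\label{prop:upper}
There is an absolute constant $C$ such that $\Delta_{\HH^n}(r)\le C\sqrt n\,\Delta_{\R^{n-1}}$ for all $n\ge 2$ and $r>0$.
\end{proposition}

Our method applies to every $S$. Let $\Xi:S\to(0,1]$ be Harish-Chandra's function, that is, the spherical function with spectral parameter $0$.

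\begin{theorem}\label{thm:sym}
Let $S$ be a symmetric space of noncompact type.
\begin{enumerate}
\item[(a)] For all $r>0$,
\[
\Delta_S(r)\ \ge\ \frac{1}{4\cdot10^{4}}\,\frac{\vol(B_r)}{\int_{B_{2r}}\Xi}.
\]
\item[(b)] There are $c,N>0$ depending only on $S$ such that $\Delta_S(r)\ge c(1+r)^{-N}$ for all $r>0$.
\item[(c)] If $S$ has rank one, then $\inf_{r>0}\Delta_S(r)>0$.
\end{enumerate}
\end{theorem}

The denominator of the covering bound is the spherical transform of $1_{B_{2r}}$ at the trivial representation. Part (a) replaces it by the value at the bottom of the $L^2$-spectrum.

It is open whether periodic packings approach $\Delta_{\HH^n}(r)$ in every dimension \cite{W1,BMP}, and we do not settle this. A short separate argument shows that their density, too, stays bounded away from zero, although with an inexplicit constant.

\begin{theorem}\label{thm:periodic}
For each $n\ge2$ there is $c_n>0$ such that, for every $r\ge1$, some closed hyperbolic $n$-manifold $M$ contains an embedded open ball of radius $r$ with $\vol(B_r)\ge c_n\vol(M)$.
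\end{theorem}

\subsection*{The idea}

Order the points of $\HH^n$ by a Busemann function. Almost all of $B_{2r}(x)$ comes after $x$: the part before $x$ has volume $2^n\vol(B_r)$, up to a polynomial in $n$. So placing balls in this order should give density about $2^{-n}$. The resulting packing, however, singles out a point at infinity. Since $G$ is not amenable, it cannot be averaged to an invariant one.

We use instead a Gibbs measure on a finite set, with activities chosen to give prescribed one-point densities. This measure is defined without the ordering, but it can be analysed along the ordering. We prove that it has an infinite-volume limit that does not depend on the exhaustion, so the limit is invariant. To make the analysis close, we add a soft repulsion outside the hard core. It cancels the attraction that two balls feel when they exclude the same later balls.

Hard-core measures with prescribed marginals are a known tool in combinatorics \cite{KK}. Our proof also uses the two-replica switching idea of van den Berg \cite{vdB}, with random bonds as in \cite{ES}.

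\section{An invariant selection theorem}

Throughout the paper $\eps=10^{-4}$.

\begin{theorem}\label{thm:select}
Let $V$ be a countable set, let $p:V\to(0,\infty)$, and let $h:V\times V\to[0,1]$ be symmetric with $h(x,x)=1$. Suppose that $V$ has a total order such that
\begin{align}
\sum_{w\le x}p_w\,h(x,w)&\le\eps &&\text{for all }x,\tag{A}\\
\sum_{u>\max(x,w)}p_u\,h(x,u)h(u,w)&\le\eps\,h(x,w)&&\text{whenever }h(x,w)<1.\tag{B}
\end{align}
Then there is a random set $X\subset V$ such that $\PP(x\in X)=p_x$ for all $x$, and $h(x,w)<1$ for all distinct $x,w\in X$. Its law is invariant under every permutation of $V$ that preserves $p$ and $h$.
\end{theorem}

The permutations need not preserve the order. Note that (A) implies $p_x\le\eps$. For $T\subset V$ we write $T_{<x}=\{u\in T:u<x\}$, and similarly $T_{\le x}$ and $T_{>x}$. We write $T+x$ for $T\cup\{x\}$.

\subsection{Chains}

A \emph{$k$-chain} from $x$ to $w$ is a sequence $x=u_0,u_1,\dots,u_{k+1}=w$ of distinct points such that
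\begin{itemize}
\item the interior points $u_1,\dots,u_k$ are greater than both $x$ and $w$;
\item $h(u_i,u_j)<1$ whenever $|i-j|\ge2$.
\end{itemize}
Its \emph{weight} is $\prod_{i=1}^kp_{u_i}\prod_{i=0}^kh(u_i,u_{i+1})$. Let $N_k(x,w)$ be the total weight of the $k$-chains from $x$ to $w$, and let $\Cat_k$ be the $k$th Catalan number.

\begin{lemma}\label{lem:chains}
$N_k(x,w)\le\Cat_k\,\eps^kh(x,w)\le(4\eps)^kh(x,w)$.
\end{lemma}

\begin{proof}
The case $k=0$ is clear. Let $k\ge1$. If $h(x,w)=1$, there are no $k$-chains. Otherwise, cutting a chain at its least interior point $u$ gives a chain from $x$ to $u$ and a chain from $u$ to $w$. By induction and (B),
\[
N_k(x,w)\le\sum_{i+j=k-1}\Cat_i\Cat_j\,\eps^{k-1}\sum_{u>\max(x,w)}p_uh(x,u)h(u,w)\le\Cat_k\,\eps^kh(x,w).\qedhere
\]
\end{proof}

\subsection{The finite-volume measures}

For finite $T\subset V$ put $W(T)=\prod(1-h(u,v))$, the product being over the two-element subsets $\{u,v\}$ of $T$. Fix a finite set $\Lambda\subset V$. We claim that there is a unique $z\in(0,\infty)^\Lambda$ for which the probability measure
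\[
\mu_\Lambda(T)\ \propto\ W(T)\prod_{u\in T}z_u\qquad(T\subset\Lambda)
\]
satisfies $\mu_\Lambda(x\in T)=p_x$ for all $x\in\Lambda$.

To see this, let $p'\in\R^\Lambda$ satisfy $0\le p'\le2p$. By (A) we can choose, in increasing order of $x\in\Lambda$, sets $J_x\subset[0,1]$ of measure $p'_x$ such that $J_x\cap J_w=\emptyset$ whenever $w<x$ and $h(x,w)=1$. For uniform $s\in[0,1]$, the set $T=\{x:s\in J_x\}$ has marginals $p'$ and satisfies $W(T)>0$. Hence $p|_\Lambda$ is an interior point of the convex hull of $\{1_T:W(T)>0\}$. The strictly convex function $t\mapsto\log\sum_TW(T)e^{\langle t,1_T-p\rangle}$ on $\R^\Lambda$ therefore tends to infinity at infinity. Its unique critical point is $t=\log z$, which proves the claim.

By uniqueness, every permutation $g$ preserving $p$ and $h$ satisfies
\begin{equation}\label{eq:equiv}
g_*\mu_\Lambda=\mu_{g\Lambda}.
\end{equation}

For $x\in\Lambda$ and any finite $\eta\subset V_{\le x}$, give each $T\subset\Lambda_{>x}$ the weight
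\[
W(T)\prod_{u\in T}\Big(z_u\prod_{w\in\eta}(1-h(u,w))\Big).
\]
Let $Z_x(\eta)\ge1$ be the total weight and $P_{x,\eta}$ the resulting probability measure. For finite $\eta\subset V_{<x}$ define
\[
q_x(\eta)=z_x\prod_{w\in\eta}(1-h(x,w))\cdot\frac{Z_x(\eta+x)}{Z_x(\eta)},\qquad a_x=q_x(\emptyset),\qquad Q_x(\eta)=\frac{q_x(\eta)}{a_x}.
\]
The numbers $q_x(\eta)$ are conditional odds, so they give the following \emph{sequential sampling} rule. Put $f(s)=s/(1+s)$ and let $(U_u)_{u\in V}$ be independent and uniform on $[0,1]$. To sample $T$ from $P_{x,\eta}$, go through $u\in\Lambda_{>x}$ in increasing order, and include $u$ if and only if
\[
U_u<f\big(q_u(\eta\cup T_{<u})\big).
\]
To sample from $\mu_\Lambda$, apply the same rule to all of $\Lambda$ with $\eta=\emptyset$.

For $w\in V_{<x}\setminus\eta$ we have $q_x(\eta+w)=\tau_x(w,\eta)\,q_x(\eta)$, where
\[
\tau_x(w,\eta)=(1-h(x,w))\,\frac{Z_x(\eta+x+w)\,Z_x(\eta)}{Z_x(\eta+x)\,Z_x(\eta+w)}\ \ge 0.
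\]

\subsection{Bounds uniform in the volume}

\begin{lemma}\label{lem:apriori}
For all $x\in\Lambda$, all finite $\eta,\eta'\subset V_{<x}$ and all $w\in V_{<x}\setminus\eta$,
\begin{gather}
1-2h(x,w)\le\tau_x(w,\eta)\le1-\tfrac12h(x,w),\label{eq:tau}\\
0\le Q_x(\eta)\le1,\qquad|Q_x(\eta)-Q_x(\eta')|\le2\sum_{v\in\eta\sd\eta'}h(x,v),\label{eq:lip}\\
\EE_{\mu_\Lambda}Q_x(T_{<x})\ge1-2\eps,\qquad a_x\le2p_x.\label{eq:a}
\end{gather}
\end{lemma}

\begin{proof}
We use downward induction on $x\in\Lambda$. By the induction hypothesis, $q_u\le2p_u$ for all $u\in\Lambda_{>x}$. So a sequential sample from any $P_{x,\zeta}$ is contained in
\[
Y=\{u\in V:U_u<2p_u\}.
\]

If $h(x,w)=1$ then $\tau_x(w,\eta)=0$ and \eqref{eq:tau} holds. Suppose that $h(x,w)<1$. We consider two experiments, in each of which we draw independent sets $T_1$ and $T_2$:
\begin{align*}
\text{Experiment 1:}&\qquad T_1\sim P_{x,\eta+x+w},\qquad T_2\sim P_{x,\eta};\\
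\text{Experiment 2:}&\qquad T_1\sim P_{x,\eta+x},\qquad\quad T_2\sim P_{x,\eta+w}.
\end{align*}
Colour the set $D=(T_1\sd T_2)\cup\{x,w\}$ as follows. Points of $T_1\setminus T_2$ and the point $x$ get colour $1$. Points of $T_2\setminus T_1$ get colour $2$. The point $w$ gets colour $i$ in Experiment $i$. Now join each differently coloured pair $\{u,v\}\ne\{x,w\}$ by an edge, independently with probability $h(u,v)$. Let $c_i$ be the probability that $x$ and $w$ are connected in Experiment $i$.

Consider an outcome with edge set $E$. Its probability, multiplied by the two normalising constants $Z_x(\cdot)$ of its experiment, equals
\begin{equation}\label{eq:weight}
\kappa\ \prod_{\{u,v\}\in E}h(u,v)\prod_{\{u,v\}\notin E}(1-h(u,v)).
\end{equation}
Here both products run over two-element subsets of $D$ other than $\{x,w\}$. The factor $\kappa$ collects the activities and the interactions involving $\eta$ or $T_1\cap T_2$. It depends only on the sets $D$ and $T_1\cap T_2$, and not on the colouring or the experiment.

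Exchanging the two colours on the component of $w$ is therefore a bijection, preserving \eqref{eq:weight}, between the outcomes of the two experiments in which $x$ and $w$ are not connected. Thus
\[
Z_x(\eta+x+w)Z_x(\eta)(1-c_1)=Z_x(\eta+x)Z_x(\eta+w)(1-c_2).
\]

By \eqref{eq:weight}, almost surely every non-adjacent pair of points of $D$ has $h<1$. So a shortest path from $x$ to $w$ is a $k$-chain for some $k\ge1$. Its interior points lie alternately in $T_2$ and $T_1$. The probability that a given $k$-chain is a path in the graph is therefore at most $2^k$ times its weight. Lemma~\ref{lem:chains} gives $c_i\le\sum_{k\ge1}(8\eps)^kh(x,w)$. We conclude that
\begin{equation}\label{eq:switch}
\tau_x(w,\eta)=(1-h(x,w))\,\frac{1-c_2}{1-c_1},\qquad0\le c_1,c_2\le9\eps\,h(x,w).
\end{equation}
This implies \eqref{eq:tau}, because $(1-h)^2\ge1-2h$ and $1-h\le(1-h/2)^2$.

Adding or removing one point at a time, we obtain \eqref{eq:lip} from \eqref{eq:tau}. Since $\mu_\Lambda$ has marginals $p$, \eqref{eq:lip} and (A) give $\EE Q_x(T_{<x})\ge1-2\eps$. Finally,
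\[
p_x=\EE f\big(a_xQ_x(T_{<x})\big)\ge(1-2\eps)\frac{a_x}{1+a_x}.
\]
As $p_x\le\eps$, this gives $a_x\le2p_x$.
\end{proof}

\subsection{The limit does not depend on the exhaustion}

Let $(\Lambda_j)$ and $(\Lambda'_j)$ be two increasing sequences of finite sets with union $V$. We suppress $j$, and use primes for the quantities attached to $\Lambda'_j$. All limits are taken as $j\to\infty$. Set
\[
\theta=\sup_{x\in V}\ \sup_{\eta\subset V_{<x}\text{ finite}}\ \limsup\frac{|q_x(\eta)-q'_x(\eta)|}{p_x}.
\]
By Lemma~\ref{lem:apriori}, $\theta\le2$. We will show that $\theta\le\theta/2$.

We need the following \emph{truncation remark}. Let $\eta_j\subset V_{<x}$ be random finite sets with $\PP(w\in\eta_j)\le2p_w$ for all $w$ outside a fixed finite set. Then
\[
\limsup\EE|q_x(\eta_j)-q'_x(\eta_j)|\le\sup_{\eta\text{ finite}}\limsup|q_x(\eta)-q'_x(\eta)|,
\]
and the same holds with $Q$ in place of $q$. Indeed, by \eqref{eq:lip} and (A), intersecting $\eta_j$ with a sufficiently large fixed finite set changes the expectation by an arbitrarily small amount, uniformly in $j$. After that, only finitely many sets $\eta$ occur.

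A \emph{coupled pair} $(T,T')$ is obtained by sequential sampling with the same variables $U_u$. The two laws are either $\mu_{\Lambda_j}$ and $\mu_{\Lambda'_j}$, in which case we put $\zeta=\emptyset$, or $P_{x,\zeta}$ and $P'_{x,\zeta}$ for fixed $x$ and $\zeta$. In both cases $T\cup T'\subset Y$.

\begin{lemma}\label{lem:coupling}
Let $(T,T')$ be a coupled pair and let $F\subset V$ be finite. Put $\pi_u=1$ for $u\in F$ and $\pi_u=2p_u$ otherwise. Then, for all $u\in V$,
\[
\limsup\PP(u\in T\sd T'\mid F\subset Y)\le4^{|F|}\,\theta\,\pi_u.
\]
\end{lemma}

\begin{proof}
Condition on $F\subset Y$. The variables $U_u$ remain independent, and $\PP(u\in Y)=\pi_u$. Write the left side as $\pi_ue_u$, so that $0\le e_u\le1$. If $u$ is never sampled, then $e_u=0$. Otherwise, for large $j$, the probability of a disagreement at $u$ given the earlier variables is at most
\[
\frac{\pi_u}{2p_u}\,\big|q_u(\zeta\cup T_{<u})-q'_u(\zeta\cup T'_{<u})\big|.
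\]
By Lemma~\ref{lem:apriori}, replacing $T'_{<u}$ by $T_{<u}$ changes $q'_u$ by at most $4p_u\sum_{v<u}h(u,v)1_{v\in T\sd T'}$. The truncation remark, dominated convergence and (A) give
\[
e_u\le\frac\theta2+2\sum_{v<u}h(u,v)\pi_ve_v\le\frac\theta2+4\eps\sup_{v<u}e_v+2\sum_{v\in F_{<u}}e_v.
\]
Let $E_i=\sup\{e_u:|F_{<u}|\le i\}$. Then $E_i\le\theta/2+4\eps E_i+2\sum_{l<i}E_l$. Hence $E_i\le\theta+3\sum_{l<i}E_l$, and $E_i\le4^i\theta$ by induction.
\end{proof}

\begin{lemma}\label{lem:theta}
$\theta=0$.
\end{lemma}

\begin{proof}
\emph{Step 1: the factors $\tau$.} Fix $x,w,\eta$ with $h(x,w)<1$, and fix $i\in\{1,2\}$. Run Experiment $i$ for $\Lambda_j$ and $\Lambda'_j$ together. Use two independent coupled pairs $(T_1,T'_1)$ and $(T_2,T'_2)$, with dominating sets $Y_1$ and $Y_2$. Use the same independent coins, with success probabilities $h(u,v)$, for the edges of both graphs.

Suppose that $x$ and $w$ are connected in exactly one of the two graphs. A shortest path in that graph is a $k$-chain with the following properties.
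\begin{enumerate}
\item[(i)] The coins of all its edges succeed, $u_1,u_3,\ldots\in Y_2$, and $u_2,u_4,\ldots\in Y_1$.
\item[(ii)] Some interior point lies in $(T_1\sd T'_1)\cup(T_2\sd T'_2)$.
\end{enumerate}
Property (ii) holds because otherwise the path would be present in both graphs. For a fixed $k$-chain, the probability of (i) is $2^k$ times its weight. By Lemma~\ref{lem:coupling}, the conditional probability of (ii) given (i) has upper limit at most $2k\,4^k\theta$. By Lemma~\ref{lem:chains} and dominated convergence,
\[
\limsup|c_i-c'_i|\le\theta\,h(x,w)\sum_{k\ge1}2k(32\eps)^k\le65\eps\,\theta\,h(x,w).
\]
Now \eqref{eq:switch} gives
\[
\limsup|\tau_x(w,\eta)-\tau'_x(w,\eta)|\le\frac{130\eps}{(1-9\eps)^2}\,\theta\,h(x,w)\le\frac{\theta}{50}\,h(x,w).
\]
This also holds when $h(x,w)=1$, since then both factors vanish.

\emph{Step 2: the functions $Q$.} Let $\eta=\{w_1,\dots,w_k\}$ and $h_i=h(x,w_i)$. Then $Q_x(\eta)$ is the product of the factors $\tau_x(w_i,\{w_1,\dots,w_{i-1}\})$. Telescoping the difference of the two products and using \eqref{eq:tau}, we get
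\begin{equation}\label{eq:Q}
\limsup|Q_x(\eta)-Q'_x(\eta)|\le\frac\theta{50}\sum_{i=1}^kh_i\prod_{l<i}\Big(1-\frac{h_l}2\Big)\le\frac\theta{25}.
\end{equation}

\emph{Step 3: the constants $a$.} Let $(T,T')$ be the coupled pair with laws $\mu_{\Lambda_j}$ and $\mu_{\Lambda'_j}$. Put $Q=Q_x(T_{<x})$ and $Q'=Q'_x(T'_{<x})$. By \eqref{eq:Q}, the truncation remark, \eqref{eq:lip}, (A), and Lemma~\ref{lem:coupling} with $F=\emptyset$,
\[
\limsup\EE|Q-Q'|\le\frac\theta{25}+4\eps\theta\le\frac\theta{20}.
\]
We have $\EE f(a_xQ)=p_x=\EE f(a'_xQ')$. Using \eqref{eq:a}, it follows that
\[
\tfrac12|a_x-a'_x|\le|a_x-a'_x|\,\EE\frac{Q}{(1+a_xQ)(1+a'_xQ)}=\big|\EE f(a'_xQ')-\EE f(a'_xQ)\big|\le2p_x\EE|Q-Q'|.
\]
So $\limsup|a_x-a'_x|\le\theta p_x/5$. Combining this with \eqref{eq:Q} gives
\[
\limsup|q_x(\eta)-q'_x(\eta)|\le\Big(\frac15+\frac2{25}\Big)\theta p_x\le\frac\theta2\,p_x.
\]
Thus $\theta\le\theta/2$, and $\theta=0$.
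\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:select}]
Choose $(\Lambda_j)$ so that $\mu_{\Lambda_j}$ converges weakly to a measure $\mu$ on the compact space $\{0,1\}^V$. Then $\mu$ has marginals $p$, and almost surely no two selected points have $h=1$. Let $g$ preserve $p$ and $h$, and put $\Lambda'_j=g\Lambda_j$. By Lemmas~\ref{lem:coupling} and~\ref{lem:theta}, $\PP(u\in T\sd T')\to0$ for every $u$. Hence $\mu_{\Lambda'_j}\to\mu$ as well, and \eqref{eq:equiv} gives $g_*\mu=\mu$.
\end{proof}

\section{The spectral bound}

\begin{corollary}\label{cor:graph}
Consider a graph on a countable set $V$ with vertex weights $m_x>0$. Put $A(x,u)=1$ if $x$ and $u$ are equal or adjacent, and $A(x,u)=0$ otherwise. Suppose that $\psi:V\to(0,\infty)$ and $L>0$ satisfy
\[
\sum_uA(x,u)m_u\psi(u)\le L\psi(x)\qquad\text{for all }x.
\]
Then there is a random independent set with marginals $\eps m_x/(4L)$ whose law is invariant under all weight-preserving automorphisms.
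\end{corollary}

\begin{proof}
Multiply kernels by the rule $(MM')(x,w)=\sum_uM(x,u)m_uM'(u,w)$, and set
\[
M=\sum_{k\ge0}\Cat_k\,(4L)^{-k}A^{k+1},\qquad h=\min(1,M),\qquad p_x=\frac{\eps m_x}{4L}.
\]
Since $\sum_k\Cat_k4^{-k}=2$, we have $\sum_wM(x,w)m_w\psi(w)\le2L\psi(x)$. Order $V$ so that $w\le x$ implies $\psi(w)\ge\psi(x)$. Then (A) follows.

The Catalan recursion gives $M^2=4L(M-A)\le4LM$. This implies (B), because $h(x,w)=M(x,w)$ whenever $h(x,w)<1$. Finally, $h=1$ on edges, and $h$ is preserved by all weight-preserving automorphisms. Apply Theorem~\ref{thm:select}.
\end{proof}

For example, suppose that the adjacency operator of a graph has norm $\varrho<\infty$ on $\ell^2(V)$. Take $m=1$, $L=\varrho+2$ and $\psi=\sum_{k\ge0}L^{-k}A^k\psi_0$, for any positive $\psi_0\in\ell^2(V)$. We obtain an automorphism-invariant random independent set of density $\eps/(4\varrho+8)$. This is an invariant counterpart of Wilf's bound $\chi\le\varrho+1$ \cite{Wilf}.

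\subsection*{Discretisation}

By Borel's theorem \cite{Bo}, $G$ has a torsion-free cocompact lattice $\Gamma$. Given $\delta>0$, partition a bounded fundamental domain for $\Gamma$ in $S$, up to a null set, into finitely many Borel cells of positive volume and diameter at most $\delta$. Choose a point in each cell and translate by $\Gamma$. This gives a $\Gamma$-invariant set $V\subset S$, with a cell $C_x$ of volume $m_x$ for each $x\in V$.

Let $X\subset V$ be a random $2r$-separated set with $\Gamma$-invariant law and $\PP(x\in X)=\lambda m_x$. The law of $gX$ depends only on the coset $g\Gamma$. Its average over $G/\Gamma$ is $G$-invariant, and has intensity $\sum_{x\in\Gamma\backslash V}\lambda m_x/\vol(\Gamma\backslash S)=\lambda$. So the existence of $X$ implies
\begin{equation}\label{eq:disc}
\Delta_S(r)\ge\lambda\vol(B_r).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:sym}(a) and (b)]
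We use standard facts about $\Xi$; see \cite{GV}. It is the average, over the stabiliser of $o$, of the exponential of a linear function of the Iwasawa projection. Hence $\log\Xi$ is $\ell$-Lipschitz for some $\ell$. The mean value property of spherical functions gives $\int_{B_t(x)}\Xi=\Xi(x)\int_{B_t}\Xi$.

Join two points of $V$ if their distance is less than $2r$. Then
\[
\sum_uA(x,u)m_u\Xi(u)\le e^{\ell\delta}\int_{B_{2r+\delta}(x)}\Xi=\Xi(x)\,e^{\ell\delta}\int_{B_{2r+\delta}}\Xi.
\]
Apply Corollary~\ref{cor:graph} and \eqref{eq:disc}, and let $\delta\to0$. This proves (a).

For $r\le1$, (b) follows from (a) and $\Xi\le1$. Let $r\ge1$, and let $C$ denote constants depending only on $S$. Let $\mathfrak a^+$ be the positive Weyl chamber and $\rho$ the half sum of the positive roots $\alpha$, counted with their multiplicities $n_\alpha$. In polar coordinates the volume density is a constant times
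\[
J(a)=\prod_{\alpha>0}(\sinh\alpha(a))^{n_\alpha}\le e^{2\rho(a)}.
\]
Harish-Chandra's estimate states that $\Xi(e^ao)\le C(1+|a|)^Ne^{-\rho(a)}$ on $\mathfrak a^+$, for some $N=N(S)$. Rescaling $a$ by a factor $2$, we obtain
\[
\int_{B_{2r}}\Xi\le C(1+r)^N\int_{a\in\mathfrak a^+,\,|a|\le r}e^{2\rho(a)}\,da.
\]
Fix a unit vector $a_0$ in the open chamber. Then $e^{2\rho(a)}\le CJ(a+a_0)$ on $\mathfrak a^+$. So the last integral is at most $C\vol(B_{r+1})$, and hence at most $C\vol(B_r)$. Now (b) follows from (a).
\end{proof}

\section{Bounds independent of the radius}

To remove the remaining dependence on $r$ we choose $h$ more carefully. We use the fact that (B) only involves points $u$ that come after both $x$ and $w$.

\begin{lemma}\label{lem:criterion}
Let $h:S\times S\to(0,1]$ be symmetric and $G$-invariant. Suppose that $\log h$ is Lipschitz and that $h(x,w)=1$ exactly when $d(x,w)\le2r$. Let $b:S\to\R$ be $1$-Lipschitz. Suppose that, for some $s,L>0$,
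\begin{align}
\int_{b(u)\le b(x)+s}h(x,u)\,du&\le L&&\text{for all }x,\tag{A$'$}\\
\int_{b(u)\ge\max(b(x),b(w))-s}h(x,u)h(u,w)\,du&\le L\,h(x,w)&&\text{whenever }d(x,w)>2r.\tag{B$'$}
\end{align}
Then $\Delta_S(r)\ge\eps\vol(B_r)/L$.
\end{lemma}

\begin{proof}
Discretise with $\delta<s$, and order $V$ by increasing $b$, breaking ties arbitrarily. Let $\ell$ be a Lipschitz constant for $\log h$ in each variable. Comparing the term indexed by $u$ with the integral over $C_u$ shows that (A) and (B) hold for $p_x=\eps e^{-2\ell\delta}m_x/L$. Apply Theorem~\ref{thm:select} and \eqref{eq:disc}, and let $\delta\to0$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

We use the upper half-space model, with points $u=(\xi,y)\in\R^{n-1}\times(0,\infty)$ and volume element $y^{-n}d\xi\,dy$. For $x=(\xi_x,y_x)$ we have
\begin{equation}\label{eq:dist}
\sinh\frac{d(x,u)}2=\frac{|x-u|}{2\sqrt{y\,y_x}},
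\end{equation}
where $|\cdot|$ is the Euclidean norm. Put $R=\sinh r$ and let $\omega_n$ be the volume of the unit ball in $\R^n$. Then $\vol(B_r)=n\omega_n\int_0^r\sinh^{n-1}t\,dt$. Comparing the integrand with the derivatives of $\sinh^nt$ and of $\sinh^{n-1}t\,\tanh t$ gives
\begin{equation}\label{eq:vol}
\omega_nR^{n-1}\tanh r\le\vol(B_r)\le2\,\omega_nR^{n-1}\tanh r.
\end{equation}

\paragraph{The first bound.}
Take $o=(0,1)$. The function $\Xi$ is the rotational average of $y^{(n-1)/2}$. With $y=e^{2t}$, the ball $B_{2r}$ is given by $|\xi|^2<4y(R^2-\sinh^2t)$. Hence
\[
\int_{B_{2r}}\Xi=2^n\omega_{n-1}\int_{-r}^r(R^2-\sinh^2t)^{\frac{n-1}2}dt\le2^n\omega_{n-1}\int_{-R}^R(R^2-v^2)^{\frac{n-1}2}dv=2^n\omega_nR^n.
\]
By Theorem~\ref{thm:sym}(a) and \eqref{eq:vol},
\begin{equation}\label{eq:first}
\Delta_{\HH^n}(r)\ge\frac\eps4\cdot\frac{2^{-n}}{\cosh r}.
\end{equation}

\paragraph{The second bound.}
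We apply Lemma~\ref{lem:criterion} with
\[
b(u)=-\log y,\qquad h(x,u)=\min\Big\{1,\ \frac{R}{\sinh(d(x,u)/2)}\Big\}^n.
\]
Put $\sigma=n\omega_n/2$, and let
\[
P_t(\xi)=\frac{t}{\sigma\,(t^2+|\xi|^2)^{n/2}}
\]
be the Poisson kernel on $\R^{n-1}$. It has integral $1$ and satisfies $P_t*P_{t'}=P_{t+t'}$.

Given $x$ and a height $y$, set
\[
a=2R\sqrt{y\,y_x},\qquad t=\sqrt{(y-y_x)^2+a^2/n}.
\]
By \eqref{eq:dist}, $h(x,u)=a^n/\max(a,|x-u|)^n$. Moreover
\[
t^2+|\xi-\xi_x|^2=|x-u|^2+a^2/n\le(1+1/n)\max(a,|x-u|)^2.
\]
Therefore
\begin{equation}\label{eq:poisson}
h(x,u)\le\sqrt e\,\sigma\,\frac{a^n}{t}\,P_t(\xi-\xi_x).
\end{equation}

Since $t\ge a/\sqrt n$, the integral in (A$'$) is at most
\[
\sqrt{en}\,\sigma\,(2R)^{n-1}\int_{e^{-s}y_x}^\infty(y\,y_x)^{\frac{n-1}2}\,\frac{dy}{y^n}=\frac{2\sqrt e}{n-1}\,e^{s(n-1)/2}\sqrt n\,\sigma\,(2R)^{n-1}.
\]

For (B$'$), let $d(x,w)>2r$. Let $a_1,t_1$ and $a_2,t_2$ be the numbers $a,t$ attached to $x$ and to $w$ at height $y$. Then $t_1+t_2\ge|y_x-y_w|$ and $a_1a_2=2Ry\cdot2R\sqrt{y_xy_w}$. By \eqref{eq:poisson} and the semigroup property,
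\begin{align*}
\int_{\R^{n-1}}h(x,u)h(u,w)\,d\xi
&\le e\sigma^2\,\frac{(a_1a_2)^n}{t_1t_2}\,P_{t_1+t_2}(\xi_x-\xi_w)\\
&\le e\sigma\Big(\frac1{t_1}+\frac1{t_2}\Big)\Big(\frac{a_1a_2}{|x-w|}\Big)^n
=e\sigma\Big(\frac1{t_1}+\frac1{t_2}\Big)(2Ry)^n\,h(x,w).
\end{align*}
We integrate this against $y^{-n}dy$ over $0<y\le e^s\min(y_x,y_w)$. We have
\[
\int_0^{e^sy_x}\frac{dy}{t_1}\le\frac{\sqrt n}{2R}\int_0^{e^sy_x}\frac{dy}{\sqrt{y\,y_x}}=\frac{e^{s/2}\sqrt n}{R},
\]
and likewise for $t_2$. So the integral in (B$'$) is at most $4e^{1+s/2}\sqrt n\,\sigma\,(2R)^{n-1}h(x,w)$.

For sufficiently small $s$, both conditions therefore hold with
\[
L=12\sqrt n\,\sigma\,(2R)^{n-1}=3\,n^{3/2}\,2^n\omega_nR^{n-1}.
\]
Lemma~\ref{lem:criterion} and \eqref{eq:vol} give
\begin{equation}\label{eq:second}
\Delta_{\HH^n}(r)\ge\frac\eps3\,(\tanh r)\,n^{-3/2}\,2^{-n}.
\end{equation}
If $r\le1$ then $1/\cosh r\ge n^{-3/2}$, and if $r\ge1$ then $\tanh r\ge3/4$. So \eqref{eq:first} and \eqref{eq:second} prove Theorem~\ref{thm:main}. \qed

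\subsection{Proof of Theorem~\ref{thm:sym}(c)}

By part (b) we may assume that $r\ge1$. Constants $C$ depend only on $S$. Since $S$ has rank one, it is Gromov hyperbolic, and there is $\beta>0$ such that $\vol(B_t)\asymp e^{\beta t}$ for $t\ge1$. Let $b(x)=\lim_{t\to\infty}(d(x,\gamma(t))-t)$ be the Busemann function of a geodesic ray $\gamma$. The four-point inequality, with one point sent to infinity along $\gamma$, reads
\begin{equation}\label{eq:four}
d(x,w)+b(u)\le\max\{d(x,u)+b(w),\ d(w,u)+b(x)\}+C.
\end{equation}

We first claim that, for $t,v\ge0$,
\begin{equation}\label{eq:lens}
\vol\{u:\ d(x,u)\le t,\ b(u)\le b(x)+v\}\le Ce^{\beta(t+v)/2}.
\end{equation}
This is clear if $v\ge t$. Otherwise let $z$ be the point at distance $(t-v)/2$ from $x$ on the ray from $x$ asymptotic to $\gamma$, so that $b(z)=b(x)-(t-v)/2$. Apply \eqref{eq:four} to $(u,z,x)$ in place of $(x,w,u)$. It shows that the set in \eqref{eq:lens} lies within distance $(t+v)/2+C$ of $z$, which proves the claim.

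Put $h(x,u)=e^{-\beta(d(x,u)-2r)_+}$. Split $S$ according to the integer parts $i$ of $(d(x,u)-2r)_+$ and $j$ of $(b(u)-b(x))_+$. Then \eqref{eq:lens} gives
\begin{equation}\label{eq:I}
\int_Sh(x,u)\,e^{-\beta(b(u)-b(x))_+}\,du\le C\sum_{i,j\ge0}e^{-\beta(i+j)}e^{\beta(2r+i+j)/2}\le Ce^{\beta r}.
\end{equation}
This proves (A$'$) with $s=1$ and $L=Ce^{\beta r}$.

For (B$'$), let $d(x,w)>2r$ and $b(u)\ge\max(b(x),b(w))-1$. By \eqref{eq:four}, either
\[
d(w,u)\ge d(x,w)+b(u)-b(x)-C,
\]
or the same holds with $x$ and $w$ exchanged. In the first case $h(u,w)\le C\,h(x,w)\,e^{-\beta(b(u)-b(x))_+}$. By \eqref{eq:I}, such $u$ contribute at most $Ce^{\beta r}h(x,w)$ to the integral. The second case is symmetric. Lemma~\ref{lem:criterion} now applies with $L\le C\vol(B_r)$. \qed

\section{The Euclidean comparison and periodic packings}

\begin{proof}[Proof of Proposition~\ref{prop:upper}]
Take an invariant random $2r$-separated set of intensity $\lambda$ in the upper half-space. Put $\delta=(\tanh r)/n\le R/n$, and keep the points with $1\le y\le1+\delta$. By \eqref{eq:dist}, their horizontal coordinates satisfy $|\xi-\xi'|^2\ge4R^2-\delta^2$. These coordinates are therefore the centres of a translation-invariant random packing of $\R^{n-1}$ by balls of radius $R(1-1/(4n^2))^{1/2}$.

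Each such ball has volume at least $\omega_{n-1}R^{n-1}/2$. The intensity of the packing is $\lambda\int_1^{1+\delta}y^{-n}dy\ge\lambda\delta/e$. Hence $\lambda\delta\,\omega_{n-1}R^{n-1}\le2e\,\Delta_{\R^{n-1}}$. By \eqref{eq:vol},
\[
\lambda\vol(B_r)\le4e\,n\,\frac{\omega_n}{\omega_{n-1}}\,\Delta_{\R^{n-1}}\le C\sqrt n\,\Delta_{\R^{n-1}}.\qedhere
\]
\end{proof}

The proof of Theorem~\ref{thm:periodic} adapts Scott's convex hull argument \cite{Sc}, in the quantitative form used by Bou-Rabee, Hagen and Patel \cite{BHP} to bound residual finiteness growth. We use three known results.

\begin{enumerate}
\item[(F1)] For each $n\ge2$, some torsion-free cocompact lattice $\Gamma<\mathrm{SO}_0(n,1)$ is the fundamental group of a compact cube complex $X$ that admits a local isometry to the Salvetti complex of a right-angled Artin group \cite{HW2,BHW}.
\item[(F2)] In a Gromov hyperbolic CAT(0) cube complex of bounded degree, the combinatorial convex hull of a $K$-quasiconvex set of vertices lies within a bounded distance of that set. The bound depends only on $K$ and the complex \cite{Hag}.
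\item[(F3)] Let $X$ be as in (F1), and let $Y\to X$ be a local isometry from a compact connected cube complex with $k$ vertices. Then $Y$ lifts to an embedding in a cover of $X$ of degree at most $k$. This is the canonical completion of \cite{HW1}, pulled back from the Salvetti complex; see also \cite[Theorem 2.6]{BHP}.
\end{enumerate}

\begin{proof}[Proof of Theorem~\ref{thm:periodic}]
Take $\Gamma$ and $X$ from (F1), and a vertex $v$ of the universal cover $\widetilde X$. Choose $D$ so that every point of $\HH^n$ is within distance $D$ of $\Gamma o$. Put
\[
\Sigma=\{\gamma\in\Gamma:d(o,\gamma o)\le r+D\}.
\]
The set $\Sigma o$ is within Hausdorff distance $D$ of the convex set $B_r$. The map $\gamma o\mapsto\gamma v$ extends to a quasi-isometry $\HH^n\to\widetilde X$. So $\Sigma v$ is $K$-quasiconvex with $K$ independent of $r$. By (F2), its convex hull $Y$ has at most $C|\Sigma|\le C'\vol(B_r)$ vertices, with constants independent of $r\ge1$.

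Apply (F3) to $Y\to X$. We obtain a subgroup $\Gamma'<\Gamma$ of index at most $C'\vol(B_r)$ such that $Y$ injects into $\Gamma'\backslash\widetilde X$. In particular, the elements of $\Sigma$ lie in distinct cosets $\Gamma'\gamma$.

Suppose that $g\in\Gamma'$ and $d(o,go)<2r$. Choose $\gamma\in\Gamma$ with $\gamma o$ within distance $D$ of the midpoint of $o$ and $go$. Then $\gamma$ and $g^{-1}\gamma$ both belong to $\Sigma$, so $g=1$. Hence $B_r$ embeds in $M=\Gamma'\backslash\HH^n$, and $\vol(M)\le C'\vol(\Gamma\backslash\HH^n)\vol(B_r)$.
\end{proof}

\end{document}
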